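\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}
\setenumerate[1]{label=(\alph*)}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Frac}{Frac}
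\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator*{\colim}{colim}

\title[Big Cohen--Macaulay algebras and localization]{Big Cohen--Macaulay
  algebras that commute with localization, in all characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
  We construct weakly functorial big Cohen--Macaulay algebras that commute
  with localization, for all excellent domains, including those of mixed
  characteristic. They glue to quasi-coherent sheaves satisfying Kodaira
  vanishing, and they define a substitute for tight closure on all noetherian
  rings that commutes with regular base change.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{}

The absolute integral closure $R^+$ of an excellent domain $R$ of positive
characteristic is a big Cohen--Macaulay algebra at every prime, by a theorem of
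Hochster and Huneke \cite{HH92}. Ring homomorphisms extend to absolute integral
closures, and $R^+$ commutes with localization. Hence the plus closure
$I \mapsto IR^+ \cap R$ has the basic properties of tight closure and, unlike
tight closure \cite{BM}, commutes with localization. For $\bQ$-algebras of
dimension at least three, $R^+$ is never Cohen--Macaulay. Extending this theory
to all characteristics is an old problem, see \cite[\S 9]{Ho04} and
\cite[\S 4.4]{Ep}. Weakly functorial big Cohen--Macaulay algebras are now known
to exist in general, but their constructions involve ultraproducts or
completions, and compatibility with localization is lost on the way. We show
that it can be kept.

\begin{theorem}
  \label{t:main}
  There is a functor $B$ from absolutely integrally closed domains and all ring
  homomorphisms to rings, together with a natural injection $A \to B(A)$, such
  that:
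  \begin{enumerate}
  \item \label{e:CM} If $R$ is an excellent domain and $\fp \subset R$ is a
    prime, then $B(R^+)_\fp$ is a balanced big Cohen--Macaulay
    $R_\fp$-algebra.
  \item \label{e:loc} We have $W^{-1}B(A) = B(W^{-1}A)$ for every
    multiplicative subset $W \subset A \setminus \{0\}$, and $B$ commutes with
    filtered colimits.
  \item \label{e:modn} We have $A/nA = B(A)/nB(A)$ for all integers $n \geq 1$.
    In particular, $B(A)=A$ in positive characteristic.
  \end{enumerate}
\end{theorem}

By \ref{e:loc}, these algebras glue to a quasi-coherent sheaf on any integral
scheme. This sheaf satisfies vanishing theorems of Kodaira type over an
excellent base, with no condition on the residue characteristics
(Theorem~\ref{t:vanishing}). Extension and contraction along $B$ gives a closure
operation on all noetherian rings. It is persistent, is trivial on regular rings,
satisfies the Brian\c{c}on--Skoda theorem and commutes with localization. For
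excellent rings it also captures colons and commutes with completion
(Theorem~\ref{t:closure}). The deep input to our proofs is Bhatt's work on $R^+$
modulo $p$ \cite{Bh}.

Weakly functorial big Cohen--Macaulay algebras in equal characteristic zero are
due to Hochster and Huneke \cite{HH95}. Schoutens \cite{Sc} and Aschenbrenner
and Schoutens \cite{AS} obtained them from ultraproducts of absolute integral
closures. In mixed characteristic, existence and weak functoriality were proved
by Andr\'e \cite{An18,An20} and, by another method, by Gabber \cite{Ga}. Later
the $p$-adic completion of $R^+$ was shown to be a big Cohen--Macaulay algebra
if $R$ is excellent and local of residue characteristic $p$ \cite{Bh,BMP}. These two
articles also contain the vanishing theorems modulo $p$ on which
Theorem~\ref{t:vanishing} is modeled. The idea of reaching all excellent domains
by combining $p$-adic constructions for all $p$ on finitely generated rings, and
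then taking filtered colimits, is as far as we know due to Gabber, cf.\
\cite{Ga}. Completing a section ring one degree at a time, in order to get an
algebraic sheaf on a projective scheme, appears in the work of Ishizuka and
Yoshikawa on perfectoidization \cite{IY}. We use both ideas.

In mixed characteristic, closure operations that capture colons have been
studied for complete local rings by Heitmann and Ma \cite{HM} and by Jiang
\cite{Ji}. In equal characteristic zero, Epstein, McDonald, R.G.\ and Schwede
\cite{EMRS} use resolutions of singularities to define closure operations that
capture colons and commute with localization. We know of no published
construction of weakly functorial big Cohen--Macaulay algebras, apart from $R^+$
in positive characteristic, that has been shown to commute with localization.

\subsection{}

The obstacle is visible in one variable. The series
$\sum_n p^n x^{-n}$ lies in the $p$-adic completion of $\bZ[x^{\pm 1}]$, but no
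power of $x$ moves it into the completion of $\bZ[x]$. We therefore complete
only after bounding the poles.

A finitely generated additive subgroup $M \subset A$ is a linear system on a
projective scheme over $\bZ$. Its integral closure $\ol{M} \subset A$ consists
of the algebraic functions whose poles are no worse than those of $M$. We put
\begin{equation}
  \label{eq:B}
  B(A) = \colim_{M} \; \varprojlim_{n} \; \ol{M}/n\ol{M},
\end{equation}
where the positive integers $n$ are ordered by divisibility. One denominator
serves for all elements of $M$, so $B$ commutes with localization. The work lies
in showing that this smaller completion is still Cohen--Macaulay. On a
projective scheme over $\bZ$ the cohomology of the resulting sheaf, twisted by
any line bundle, turns out to be complete. Hence Bhatt's vanishing theorems
modulo $p$ imply integral vanishing theorems. Beilinson's resolution of the
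diagonal converts these into depth estimates at all points, including the points
of characteristic zero. An approximation argument then reaches all excellent
domains.

\subsection{Plan of the article}

Section~\ref{s:results} states the results in detail and lists the theorems we
quote. The formal properties of $B$ are proved in section~\ref{s:functor}.
Section~\ref{s:projective} treats projective schemes over $\bZ$. In
section~\ref{s:excellent} we deduce Theorems~\ref{t:vanishing} and \ref{t:main}.
The closure operation is studied in section~\ref{s:closure}.
Appendix~\ref{s:appendix} contains the approximation result. It does not involve
$B$ and can be read on its own.

\subsection{Conventions}
\label{s:conventions}

Rings are commutative. A ring is called finitely generated if it is so as a
$\bZ$-algebra. A domain has characteristic zero if it contains $\bZ$; this
includes mixed characteristic. The letter $p$ denotes a prime number, and $G/p$
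means $G/pG$. An algebra $C$ over a noetherian local ring $(R,\fm)$ is
\textbf{balanced big Cohen--Macaulay} if $\fm C \neq C$ and every system of
parameters of $R$ is a regular sequence on $C$.

A domain is \textbf{absolutely integrally closed} (a.i.c.) if every monic
polynomial over it is a product of monic linear factors. Localizations of
a.i.c.\ domains are a.i.c., and their local rings are strictly henselian. We
write $R^+$ for the integral closure of a domain $R$ in an algebraic closure of
its fraction field. If $R$ is given as a subring of an a.i.c.\ domain $A$, we
form $R^+$ inside $A$. Every homomorphism from $R$ to an a.i.c.\ domain extends
to $R^+$.

For an abelian group $G$ put
$\wh{G} = \varprojlim_n G/nG = \prod_p \varprojlim_k G/p^kG$. Recall that
$\wh{G}/n\wh{G} = G/nG$, and that $\wh{G}$ is torsion-free if $G$ is.

\section{Description of the main results}
\label{s:results}

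We describe the sheaves and the closure operation attached to the functor $B$
of Theorem~\ref{t:main}.

\subsection{Vanishing theorems}

Let $Y$ be an integral scheme and fix an algebraic closure of its function
field. By Theorem~\ref{t:main}.\ref{e:loc} there are quasi-coherent
$\cO_Y$-algebras $\cO_Y^+ \to \cB_Y$ whose sections on a nonempty affine open
subset $\Spec D$ are $D^+ \to B(D^+)$. In positive characteristic
$\cB_Y = \cO_Y^+$, so we state the following result in characteristic zero only.

\begin{theorem}
  \label{t:vanishing}
  Let $R$ be an excellent domain of characteristic zero. Let
  $Y \subset \bP^r_R$ be an integral closed subscheme that maps onto $\Spec R$,
  with generic fiber of dimension $\delta$.
  \begin{enumerate}
  \item \label{e:pos} We have $H^i(Y, \cB_Y(n)) = 0$ for $i>0$ and $n \geq 1$.
  \item \label{e:alt} If $\delta = 0$, then $B(R^+) \to \RG(Y, \cB_Y)$ is an
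    isomorphism.
  \item \label{e:neg} If $(R,\fm)$ is local, then
    $H^i_\fm(\RG(Y, \cB_Y(-n))) = 0$ for $i < \dim R + \delta$ and $n \geq 1$.
  \end{enumerate}
\end{theorem}

For example, if $Y$ is a complex projective variety, then
$H^i(Y, \cB_Y(-n))=0$ for $i < \dim Y$ and $n \geq 1$, for every projective
embedding, and the sheaf $\cB_Y$ does not depend on the embedding.
Part~\ref{e:alt} implies that $R \to B(R^+)$ factors through $\RG(Y,\cO_Y)$. For
birational $Y$ such a factorization holds for any sufficiently functorial big
Cohen--Macaulay algebras, by Schwede \cite{Sch}.

\subsection{The closure operation}

\begin{definition}
  \label{d:closure}
  Let $N \subset E$ be finitely generated modules over a noetherian ring $R$.
  The \textbf{$B$-closure} $N^B \subset E$ consists of the elements whose image
  in $B(A) \otimes_R E/N$ is zero for every homomorphism from $R$ to an a.i.c.\
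  domain $A$.
\end{definition}

Replacing $B(A)$ by $A$ in this definition gives the plus closure.

\begin{theorem}
  \label{t:closure}
  Let $R$, $N$, $E$ be as above and let $I \subset R$ be an ideal.
  \begin{enumerate}
  \item \label{e:pers} The operation $N \mapsto N^B$ is extensive,
    order-preserving and idempotent. It is persistent: for any homomorphism
    $R \to S$ of noetherian rings, $N^B$ maps into the $B$-closure of the image
    of $S \otimes_R N$ in $S \otimes_R E$.
  \item \label{e:base} If $R \to S$ is a regular homomorphism of noetherian
    rings, then $S \otimes_R N^B = (S \otimes_R N)^B$. In particular,
    $B$-closure commutes with localization, with smooth base change, and with
    completion of excellent local rings.
  \item \label{e:plus} If a positive integer kills $E/N$, for instance if $R$
    has positive characteristic, then $N^B$ is the plus closure of $N$.
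  \item \label{e:finite} If $R \subset S$ is a finite extension, then
    $(IS)^B \cap R = I^B$.
  \item \label{e:reg} If $R$ is regular, then $N^B=N$.
  \item \label{e:colon} If $R$ is excellent, local and equidimensional, with
    system of parameters $x_1, \dots, x_m$, then
    $(x_1, \dots, x_i)^B : x_{i+1} = (x_1, \dots, x_i)^B$ for $0 \leq i<m$.
  \item \label{e:BS} If $I$ is generated by $r \geq 1$ elements, then
    $\ol{I^{n+r-1}} \subset (I^n)^B \subset \ol{I^n}$ for all $n \geq 1$, where
    the bar denotes integral closure.
  \end{enumerate}
\end{theorem}

The point of this theorem is \ref{e:base}. Properties like \ref{e:pers},
\ref{e:reg} and \ref{e:colon} are the usual consequences of weak functoriality
\cite{HH95}, and so is \ref{e:BS}, by Rodr\'iguez-Villalobos and Schwede
\cite{RS}. We do not study test elements.

\subsection{Quoted results}

Besides standard commutative algebra we use the following theorems.

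\begin{theorem}[{\cite[Thm.~1.1]{HH92}, \cite[Thm.~1.1]{Bh}}]
  \label{t:HHB}
  Let $R$ be an excellent domain and $\fp \subset R$ a prime containing $p$.
  Then $(R^+/p)_\fp$ is a balanced big Cohen--Macaulay $(R/p)_\fp$-algebra.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.3]{Bh}}]
  \label{t:Bhatt}
  Let $V$ be the henselization of $\bZ_{(p)}$. Let $X$ be an integral scheme,
  proper and flat over $V$ of relative dimension $d$, with a semiample and big
  line bundle $L$. Then there is a finite surjective morphism
  $\pi \colon Y \to X$ such that the pullback
  $H^i(X, L^n/p) \to H^i(Y, \pi^*L^n/p)$ is zero if $i>0$ and $n \geq 0$, and
  also if $i<d$ and $n<0$.
\end{theorem}

\begin{theorem}[{\cite[Thm.~1.2]{CMPT}, \cite[Thm.~8.1]{GLL}; see also \cite{BE}}]
  \label{t:Noether}
  Let $X \subset \bP^a_\bZ$ be a closed subscheme all of whose fibers over $\bZ$
  have dimension $d$. Then there is a finite morphism
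  $\pi \colon X \to \bP^d_\bZ$ with $\pi^*\cO(1) \cong \cO_X(c)$ for some
  $c \geq 1$.
\end{theorem}

\begin{theorem}[\cite{Po}]
  \label{t:Popescu}
  If $R \to S$ is a regular homomorphism of noetherian rings, then $S$ is a
  filtered colimit of smooth $R$-algebras. If a finite system of polynomial
  equations over an excellent local ring has a solution in the completion, then
  it has a solution in the henselization.
\end{theorem}

\section{The functor \texorpdfstring{$B$}{B}}
\label{s:functor}

We construct $B$ and prove all of Theorem~\ref{t:main} except part~\ref{e:CM}.

\subsection{Integral closures of lattices}

Let $A$ be an a.i.c.\ domain. A \textbf{lattice} in $A$ is a finitely generated
additive subgroup. The product $MN$ of two lattices is the lattice generated by
the products of their elements, and $M^0$ is generated by $1$.

\begin{definition}
  The \textbf{integral closure} $\ol{M}$ of a lattice $M$ is the set of all
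  $a \in A$ satisfying an equation
  \begin{equation}
    \label{eq:dep}
    a^m + c_1 a^{m-1} + \dots + c_m = 0
    \quad \text{with } m \geq 1 \text{ and } c_i \in M^i.
  \end{equation}
\end{definition}

Equivalently, $at \in A[t]$ is integral over the graded subring $\bZ[Mt]$
generated by $Mt$. Hence $\ol{M}$ is a subgroup containing $M$, and
$N \subset \ol{M}$ implies $\ol{N} \subset \ol{M}$. The group $\ol{M}$ does not
change if $A$ is replaced by an a.i.c.\ subring containing $M$. A homomorphism
$\varphi$ of a.i.c.\ domains maps $\ol{M}$ into $\ol{\varphi(M)}$.

\begin{lemma}
  \label{l:lattices}
  Let $M, N \subset A$ be lattices.
  \begin{enumerate}
  \item \label{e:prod} We have $\ol{M} \cdot \ol{N} \subset \ol{MN}$.
  \item \label{e:scale} We have $\ol{wM} = w\ol{M}$ for $0 \neq w \in A$.
  \item \label{e:cofinal} If $1 \in M$ and $N \subset \bZ[M]^+$, then
    $\ol{N} \subset \ol{M^n}$ for some $n$.
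  \end{enumerate}
\end{lemma}

\begin{proof}
  \ref{e:prod} If $a \in \ol{M}$ and $b \in \ol{N}$, then $abst \in A[s,t]$ is
  integral over $\bZ[Ms,Nt]$. Take the component of bidegree $(m,m)$ of a monic
  equation of degree $m$.

  \ref{e:scale} The roots of $Z^m + \sum w^i c_i Z^{m-i}$ are $w$ times the
  roots of $Z^m + \sum c_i Z^{m-i}$, and the latter polynomial splits over $A$.

  \ref{e:cofinal} For large $n$, each of finitely many generators of $N$
  satisfies a monic equation with coefficients in $M^n$. Since
  $M^n \subset M^{ni}$ for $i \geq 1$, we get $N \subset \ol{M^n}$.
\end{proof}

\subsection{Definition and formal properties}

The subgroups $\ol{M}$ form a directed set with union $A$. We define $B(A)$ by
\eqref{eq:B}, that is, as the colimit of the completions of these subgroups. By
Lemma~\ref{l:lattices}.\ref{e:prod} the multiplication of $A$ induces a ring
structure on $B(A)$ for which $A \to B(A)$ is a homomorphism. Everything is
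functorial in $A$. Clearly $B$ commutes with directed unions. In particular,
\begin{equation}
  \label{eq:union}
  B(A) = \colim_D B(D^+),
\end{equation}
where $D$ runs over the finitely generated subrings of $A$.

\begin{lemma}
  \label{l:rigid}
  Let $\varphi \colon A' \to A$ be a homomorphism of a.i.c.\ domains that is
  injective on a subring $D$. Then $\varphi$ maps $D^+$ isomorphically onto
  $\varphi(D)^+$.
\end{lemma}

\begin{proof}
  A nonzero ideal of $D^+$ meets $D$ nontrivially, so $\varphi$ is injective on
  $D^+$. The image contains all roots of monic polynomials over $\varphi(D)$,
  because monic polynomials over $D$ split over $D^+$.
\end{proof}

\begin{proposition}
  \label{p:formal}
  Parts \ref{e:loc} and \ref{e:modn} of Theorem~\ref{t:main} hold, and
  $A \to B(A)$ is injective.
\end{proposition}

\begin{proof}
  We have $B(A)/nB(A) = \colim_M \ol{M}/n\ol{M} = A/nA$.

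  Consider the map $W^{-1}B(A) \to B(W^{-1}A)$. Let $N \subset W^{-1}A$ be a
  lattice and choose $w \in W$ with $wN \subset A$. By
  Lemma~\ref{l:lattices}.\ref{e:scale}, multiplication by $w$ identifies the
  completion of $\ol{N}$ with that of $\ol{wN} \subset A$. This shows
  surjectivity. Let $M \subset A$ be a lattice contained in $N$, and let $b$ be
  an element of the completion of $\ol{M}$ that vanishes in the completion of
  $\ol{N}$. Then $wb$ vanishes in the completion of $\ol{wN}$, hence in $B(A)$.
  This shows injectivity.

  Let $A = \colim A_\lambda$ be a filtered colimit. A finitely generated subring
  $D \subset A$ is finitely presented, so its inclusion lifts to a map
  $s \colon D \to A_\mu$. By Lemma~\ref{l:rigid} we have $s(D)^+ \cong D^+$.
  Hence $\colim B(A_\lambda) \to B(A)$ is surjective, by \eqref{eq:union}. Let
  $D' \subset A_\lambda$ be finitely generated and let $b \in B(D'^+)$ vanish in
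  $B(A)$. Then $b$ vanishes in $B(D^+)$ for some $D$ containing the image of
  $D'$. For large $\mu$ the ring $s(D)$ contains the image of $D'$ in $A_\mu$.
  So $b$ vanishes in $B(s(D)^+) \cong B(D^+)$, and therefore in $B(A_\mu)$.

  A finitely generated domain $D$ has a residue field of some characteristic
  $p$, so $B(D^+)/p = D^+/p \neq 0$. A filtered colimit of nonzero rings is
  nonzero, so $B(A) \neq 0$ for all $A$. Thus the field $\Frac A$ embeds into
  $B(\Frac A)$, and $A \to B(A)$ is injective.
\end{proof}

\section{Projective schemes over the integers}
\label{s:projective}

In this section $X \subset \bP^a_\bZ$ is an integral closed subscheme that is
flat over $\bZ$. All its fibers have the same dimension $d$. Let $K$ be its
function field, with algebraic closure $\Omega$. The sheaves $\cO_X^+$ and
$\cB_X$ have no $\bZ$-torsion, and $\cB_X/p = \cO_X^+/p$. A line bundle is
called big if it is big on $X_\bQ$. We prove the following result.

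\begin{theorem}
  \label{t:arith}
  Let $L$ be a semiample and big line bundle on $X$. Then
  $H^i(X, \cB_X \otimes L) = 0$ for $i>0$. The group
  $H^i(X, \cB_X \otimes L^{-1})$ is zero for $i \neq d$ and torsion-free for
  $i=d$.
\end{theorem}

\subsection{Cohomology modulo \texorpdfstring{$p$}{p}}

\begin{lemma}
  \label{l:modp}
  Let $L$ be semiample and big. Then $H^i(X, \cO_X^+/p \otimes L^n) = 0$ if
  $i>0$ and $n \geq 0$, and also if $i \neq d$ and $n<0$.
\end{lemma}

\begin{proof}
  The case $i>d$ is clear because the fiber over $p$ has dimension $d$. The
  group in question is the colimit of the groups $H^i(X', L^n/p)$, where $X'$
  runs over the normalizations of $X$ in finite extensions $K' \subset \Omega$
  of $K$. Fix $X'$, and let $V$ be the henselization of $\bZ_{(p)}$. The scheme
  $X'_V$ is normal and has the same fiber over $p$ as $X'$. It is a finite
  disjoint union of integral schemes $X_j$ whose function fields $K_j$ are
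  algebraic over $K'$. Theorem~\ref{t:Bhatt} gives finite covers $Y_j \to X_j$
  that kill the relevant cohomology, and we may take them integral.

  The function field of $Y_j$ is generated over $K_j$ by finitely many elements
  that are algebraic over $K'$. Let $K'' \subset \Omega$ be a splitting field
  over $K'$ of all their minimal polynomials, and let $X''$ be the normalization
  of $X$ in $K''$. Each component of $X''_V$ is normal, and is finite and
  surjective over some $X_j$. The function field of $Y_j$ embeds over $K_j$ into
  the function field of this component. Hence $X''_V \to X'_V$ factors through
  $\coprod Y_j$, and $H^i(X', L^n/p) \to H^i(X'', L^n/p)$ is zero.
\end{proof}

\subsection{The graded integral closure}
\label{s:graded}

We may assume that none of the coordinates $x_0, \dots, x_a$ vanishes
identically on $X$. Let $M \subset K$ be the lattice generated by the elements
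$m_j = x_j/x_0$. Then $S = \bZ[Mt]$ is the homogeneous coordinate ring of $X$.
It is generated by the elements $f_j = m_jt$. The integral closure of $S$ in
$\Omega[t]$ is the graded ring
\[
  T = \bigoplus_{n \geq 0} T_n, \qquad T_n = \ol{M^n} \, t^n.
\]
Integral closure commutes with localization, so $T[1/f_j]$ is the integral
closure of $S[1/f_j]$ in $\Omega[t^{\pm 1}]$, and $\cO_X^+$ is the sheaf
associated with $T$. Moreover
\begin{equation}
  \label{eq:sections}
  \Gamma(X, \cO_X^+(n)) = T_n \quad \text{for } n \geq 0.
\end{equation}
Indeed, each section comes from some $X'$ that is finite over $X$, and the ring
$\bigoplus_{n \geq 0} \Gamma(X', \cO_{X'}(n))$ is finite over $S$.

Let $\wh{T}$ denote the graded $S$-module $\bigoplus_n \wh{T_n}$. By
Lemma~\ref{l:lattices}.\ref{e:scale}, the degree zero part of $\wh{T}[1/f_j]$ is
the colimit over $n$ of the completions of the groups $\ol{(M/m_j)^n}$. By
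Lemma~\ref{l:lattices}.\ref{e:cofinal} this colimit is $B(\bZ[M/m_j]^+)$. The
same description applies on overlaps, with all maps induced by inclusions of
subgroups of $\Omega$. Hence $\cB_X$ is the sheaf associated with $\wh{T}$.

\begin{lemma}
  \label{l:lift}
  For $n \geq 0$ the map $T_n/p \to \RG(X, \cO_X^+(n)/p)$ is an isomorphism.
\end{lemma}

\begin{proof}
  The higher cohomology vanishes by Lemma~\ref{l:modp}, and the map on $H^0$ is
  injective by \eqref{eq:sections}. We have to lift a given section $s$ of
  $\cO_X^+(n)/p$ to $T_n$. If $d=0$, then $X$ is affine and this is clear. Let
  $d \geq 1$. Represent $s$ by elements $s_j \in T[1/f_j]$ of degree $n$.

  We first find a lift that need not be homogeneous. Form $S^+ \supset T$ in an
  algebraic closure of $\Omega(t)$. The ideal $(f_0, \dots, f_a)$ of $S/p$ is
  maximal of height $d+1 \geq 2$. By Theorem~\ref{t:HHB}, the local cohomology
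  of $S^+/p$ at this ideal vanishes in degrees $0$ and $1$. Hence there is
  $\sigma \in S^+$ with $\sigma - s_j \in pS^+[1/f_j]$ for all $j$.

  Choose a finite extension $K' \subset \Omega$ of $K$ such that
  $s_j \in K't^n$ for all $j$. The integral closure of $S$ in $K'(t)$ is the
  graded ring $S' = T \cap K'[t]$. Let $g \in S'[Z]$ be the minimal polynomial
  of $\sigma$ over $K'(t)$, and let $m$ be its degree. The element
  $(\sigma - s_j)/p$ is integral over $S[1/f_j]$, so its minimal polynomial
  satisfies
  \[
    p^{-m} g(s_j + pZ) \in S'[1/f_j][Z].
  \]
  Give $Z$ degree $n$, and let $h \in S'[Z]$ be the homogeneous component of $g$
  of degree $nm$. It is monic of degree $m$ in $Z$. The substitution
  $Z \mapsto s_j + pZ$ preserves degrees. Therefore $p^{-m}h(s_j+pZ)$ is a
  homogeneous component of $p^{-m}g(s_j+pZ)$, and so it is a monic polynomial
  over $S'[1/f_j]$.

  Since $h$ is homogeneous, it has a root $\tau \in \Omega t^n$. This root is
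  integral over $S$, so $\tau \in T_n$. The element $(\tau - s_j)/p$ is a root
  of $p^{-m}h(s_j+pZ)$, so it lies in $T[1/f_j]$. Thus $\tau$ lifts $s$.
\end{proof}

\subsection{Completeness of cohomology}

Call a complex $C$ of abelian groups \textbf{complete} if
$\mathbf{R}\Hom(\bQ, C) = 0$. Complete complexes are stable under shifts, cones,
direct summands and derived limits. Every group $\wh{G}$ is complete, since it
is the derived limit of the groups $G/n!\,G$.

\begin{lemma}
  \label{l:Nakayama}
  Let $C$ be complete, and assume that $H^i(C \otimes^{\mathbf{L}} \bZ/p) = 0$
  for a fixed $i$ and all $p$. Then $H^i(C)=0$, and $H^{i+1}(C)$ is
  torsion-free.
\end{lemma}

\begin{proof}
  The long exact sequence of multiplication by $p$ shows that $H^i(C)$ is
  divisible and $H^{i+1}(C)$ is torsion-free. In the derived category of $\bZ$,
  the complex $H^i(C)[-i]$ is a direct summand of $C$. So
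  $\Hom(\bQ, H^i(C)) = 0$, and a divisible group with this property is zero.
\end{proof}

\begin{proposition}
  \label{p:complete}
  We have $\RG(X, \cB_X(n)) = \wh{T_n}$ for $n \geq 0$. For every line bundle
  $L$ on $X$ the complex $\RG(X, \cB_X \otimes L)$ is complete.
\end{proposition}

\begin{proof}
  Let $n \geq 0$ and $k \geq 1$. The Koszul complex of $f_0^k, \dots, f_a^k$ is
  an exact complex of vector bundles
  \[
    0 \to \cO_X(n) \to \cO_X(n+k)^{\oplus (a+1)} \to \dots \to
    \cO_X(n+(a+1)k) \to 0.
  \]
  Tensor it with $\cO_X^+/p$ and take global sections. By Lemma~\ref{l:lift} we
  see that the Koszul complex
  \[
    0 \to \wh{T_n} \to \wh{T_{n+k}}^{\,\oplus (a+1)} \to \dots \to
    \wh{T_{n+(a+1)k}} \to 0
  \]
  is exact modulo every $p$. Its terms are complete and torsion-free, so it is
  exact by Lemma~\ref{l:Nakayama}. The colimit of these complexes over $k$ is
  the degree $n$ part of the augmented \v{C}ech complex of $\wh{T}$ with respect
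  to $f_0, \dots, f_a$. This proves the first claim, by \ref{s:graded}.

  Choose a left resolution of $L^{-1}$ by finite direct sums of sheaves
  $\cO_X(-n)$ with $n \geq 0$. Let $P$ be its stupid truncation in degrees
  $-k, \dots, 0$, where $k \geq \dim X$, and put $\cF = H^{-k}(P)$. The last
  arrow of the triangle $\cF[k] \to P \to L^{-1} \to \cF[k+1]$ lies in
  $H^{k+1}(X, L \otimes \cF) = 0$. So $L^{-1}$ is a direct summand of $P$ in the
  derived category. Dually, $L$ is a direct summand of a bounded complex of
  finite direct sums of sheaves $\cO_X(n)$ with $n \geq 0$. The second claim
  therefore follows from the first.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:arith}]
  The complexes $\RG(X, \cB_X \otimes L^{\pm 1})$ are complete by
  Proposition~\ref{p:complete}. Their derived reductions modulo $p$ are the
  complexes $\RG(X, \cO_X^+/p \otimes L^{\pm 1})$. Apply Lemmas~\ref{l:modp} and
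  \ref{l:Nakayama}.
\end{proof}

\section{Excellent domains}
\label{s:excellent}

We prove Theorem~\ref{t:vanishing}, first over finitely generated domains and
then in general. The Cohen--Macaulay property is the special case
$Y = \Spec R$.

\subsection{Finitely generated domains}

\begin{proposition}
  \label{p:fg}
  Let $R$, $Y$, $\delta$ be as in Theorem~\ref{t:vanishing}, and assume that $R$
  is finitely generated. Then parts \ref{e:pos} and \ref{e:alt} of that theorem
  hold. For every ideal $I \subset R$ and every $n \geq 1$ we have
  \begin{equation}
    \label{eq:depth}
    H^i_I(\RG(Y, \cB_Y(-n))) = 0 \quad \text{for } i < \hgt I + \delta.
  \end{equation}
\end{proposition}

\begin{proof}
  Embed $\Spec R$ as a closed subscheme of an affine space over $\bZ$. Let $X$
  be its projective closure, of relative dimension $d$. Let $\widetilde{Y}$ be
  the closure of $Y$ in $X \times \bP^r_\bZ$. It has relative dimension
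  $d + \delta$ over $\bZ$. Let $f \colon \widetilde{Y} \to X$ be the projection,
  put $H = f^*\cO_X(1)$, and let $L$ be the pullback of $\cO_{\bP^r}(1)$. The
  line bundle $L^n \otimes H^k$ is ample for $n,k \geq 1$. If $\delta=0$, then
  $H^k$ is semiample and big for $k \geq 1$.

  The open subscheme $Y = f^{-1}(\Spec R)$ is the non-vanishing locus of a
  section of $H$. Hence
  \[
    H^i(Y, \cB_Y(n)) = \colim_k
    H^i(\widetilde{Y}, \cB_{\widetilde{Y}} \otimes L^n \otimes H^k).
  \]
  Theorem~\ref{t:arith} now gives \ref{e:pos}, and the vanishing of the higher
  cohomology in \ref{e:alt}.

  We turn to \eqref{eq:depth}. Choose $\pi \colon X \to \bP^d_\bZ$ and $c$ as in
  Theorem~\ref{t:Noether}, and put
  \[
    \cF = \mathbf{R}(\pi f)_*(\cB_{\widetilde{Y}} \otimes L^{-n})
    \otimes \cO(-1).
  \]
  For $j \geq 0$ we have
  \[
    \RG(\bP^d_\bZ, \cF(-j)) = \RG\big(\widetilde{Y},
    \cB_{\widetilde{Y}} \otimes (L^n \otimes H^{c(j+1)})^{-1}\big).
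  \]
  By Theorem~\ref{t:arith} this is a flat $\bZ$-module placed in degree
  $d+\delta$. Let $\mathcal{E}_j$ be the sheaf of relative $j$-forms on
  $\bP^d_\bZ$, twisted by $\cO(j)$. Beilinson's Koszul resolution of the
  diagonal \cite{Be} has the terms $\cO(-j) \boxtimes \mathcal{E}_j$. It
  exhibits $\cF$ as an iterated extension of the complexes
  \[
    \RG(\bP^d_\bZ, \cF(-j)) \otimes^{\mathbf{L}}_\bZ \mathcal{E}_j[j],
    \qquad 0 \leq j \leq d.
  \]
  Each of them is a flat quasi-coherent sheaf placed in degree
  $d + \delta - j \geq \delta$. As $\bP^d_\bZ$ is regular, we obtain
  $H^i_z(\cF_z) = 0$ for all points $z$ and all $i < \dim \cO_z + \delta$.

  Put $G = \RG(Y, \cB_Y(-n))$. Let $\fp \in \Spec R$ and $z = \pi(\fp)$. Since
  $\pi$ is finite, $\hgt \fp \leq \dim \cO_z$, and $H^i_\fp(G_\fp)$ is a direct
  summand of $H^i_z(\cF_z)$. So $H^i_\fp(G_\fp) = 0$ for
  $i < \hgt \fp + \delta$. Suppose that $i$ is minimal with $H^i_I(G) \neq 0$,
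  and let $\fp$ be an associated prime of this module. Then $\fp \supset I$ and
  $H^i_\fp(G_\fp) = H^0_\fp(H^i_I(G)_\fp) \neq 0$. Therefore
  $i \geq \hgt I + \delta$. This proves \eqref{eq:depth}.

  The case $r=0$ of \eqref{eq:depth} says that
  \begin{equation}
    \label{eq:depth-affine}
    H^i_I(B(D^+)) = 0 \quad \text{for } i < \hgt I,
  \end{equation}
  for each finitely generated domain $D$ of characteristic zero and each ideal
  $I \subset D$. In particular, $B(D^+)$ is a torsion-free $D$-module.

  It remains to compute $H^0(Y, \cB_Y)$ if $\delta = 0$. Let $Y'$ be the
  normalization of $Y$, and $R'$ the normalization of $R$ in the function field
  of $Y$. Then $H^0(Y, \cB_Y) = H^0(Y', \cB_{Y'})$ and $R'^+=R^+$. The proper
  birational map $Y' \to \Spec R'$ is an isomorphism over an open subset $U$
  whose complement has codimension at least two. Consider the maps
  \[
    B(R^+) \to H^0(Y', \cB_{Y'}) \to H^0(U, \cB_U).
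  \]
  The second is injective because $\cB_{Y'}$ is torsion-free. The composition is
  bijective by \eqref{eq:depth-affine} for $D=R'$. So the first map is
  bijective.
\end{proof}

\subsection{\v{C}ech complexes}
\label{s:Cech}

The approximation argument involves homomorphisms that are not injective, so we
make the functoriality explicit. Let $\Omega$ be an algebraically closed field,
and let $\nu_0=1, \nu_1, \dots, \nu_r$ be nonzero elements of $\Omega$. For a
subring $D \subset \Omega$ put
\[
  Y_D = \Proj D[\nu_0t, \dots, \nu_rt] \subset \bP^r_D.
\]
The intersection of the standard charts indexed by a nonempty set $J$ has the
coordinate ring $D_J = D[\nu_i/\nu_j \mid 0 \leq i \leq r,\ j \in J]$. The
\v{C}ech complex $G_n(D)$ computing $\RG(Y_D, \cB_{Y_D}(n))$ is built from the
modules $B(D_J^+) \otimes_{D_J} \nu_j^n D_J$, where $j$ is any element of $J$.
We have $G_n(D) = G_n(D^+)$. By Proposition~\ref{p:formal}, the formation of
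$G_n(D)$ commutes with directed unions and with localizations of $D$.

Let $(\Omega', \nu', D')$ be a second datum of this kind, with the same $r$. Let
$C \subset \Omega'$ be an a.i.c.\ subring containing $D'$ and all
$(\nu'_i)^{\pm 1}$. Then $C$ contains all the rings $(D'_J)^+$. Hence any
homomorphism $\varphi \colon C \to \Omega$ with $\varphi(\nu'_i) = \nu_i$ and
$\varphi(D') \subset D$ induces a map $G_n(D') \to G_n(D)$.

\subsection{The general case}

\begin{proof}[Proof of Theorem~\ref{t:vanishing}]
  We may assume that no coordinate vanishes identically on $Y$. Let $\Omega$ be
  the algebraic closure of the function field of $Y$, and let $\nu_i$ be the
  $i$-th coordinate divided by the zeroth. Then $Y = Y_R$. The complex $G_n(R)$
  is the colimit of the complexes $G_n(R_0)$ for the finitely generated subrings
  $R_0 \subset R$. If $\delta=0$, then the $\nu_i$ are algebraic over all
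  sufficiently large $R_0$. So \ref{e:pos} and \ref{e:alt} follow from
  Proposition~\ref{p:fg}.

  For \ref{e:neg} put $m = \dim R$, $A = R^+$ and $G = G_{-n}$, and let $x$ be a
  system of parameters of $R$. Let $i < m+\delta$, and let $\eta$ be an element
  of $H^i_\fm(G(R)) = H^i_{(x)}(G(A))$. It comes from $H^i_{(x)}(G(R_0))$ for
  some finitely generated subring $R_0 \subset A$ containing $x$. Since $G$
  commutes with localization, it suffices to show that
  \begin{equation}
    \label{eq:tozero}
    H^i_{(x)}(G(R_0)) \to H^i_{(x)}(G(A_\fn))
  \end{equation}
  is zero for each maximal ideal $\fn \subset A$. By
  Proposition~\ref{p:approx} below, the inclusion $R_0 \to A_\fn$ factors as
  $R_0 \subset R_1 \to A_\fn$, where $R_1$ is a finitely generated domain with
  $\hgt(xR_1) \geq m$.

  Put $U = R_0[\nu_1^{\pm 1}, \dots, \nu_r^{\pm 1}] \subset \Omega$. Let $\fq$
  be a minimal prime of $R_1 \otimes_{R_0} U$ contained in the kernel of
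  $R_1 \otimes_{R_0} U \to \Omega$. Then $\fq$ contracts to zero in $U$, and in
  particular in $R_0$. The ring $R_1 \otimes_{R_0} U$ becomes flat over $R_1$
  after inverting the nonzero elements of $R_0$. So $\fq$ also contracts to zero
  in $R_1$. Thus the domain $C_0 = (R_1 \otimes_{R_0} U)/\fq$ contains $R_1$ and
  $U$. Its generic fiber over $R_1$ is an irreducible component of the base
  change of the generic fiber of $U$ over $R_0$. Hence
  \[
    \delta_1 := \operatorname{trdeg}_{R_1} C_0
    = \operatorname{trdeg}_{R_0} U \geq \delta.
  \]

  Put $C = C_0^+$ and extend $C_0 \to \Omega$ to $\varphi \colon C \to \Omega$.
  Write $G'$ for the complexes of \ref{s:Cech} formed in $\Frac C$, with the
  elements $\nu_i \in U$. Then $\varphi$ induces the vertical arrows of a
  commutative diagram
  \[
    \begin{array}{ccc}
      G'(R_0) & \longrightarrow & G'(R_1) \\
      \downarrow & & \downarrow \\
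      G(R_0) & \longrightarrow & G(A_\fn).
    \end{array}
  \]
  The left arrow is an isomorphism by Lemma~\ref{l:rigid}, because $\varphi$ is
  the identity on $U$. The generic fiber of $Y_{R_1}$ has dimension $\delta_1$,
  and $i < \hgt(xR_1) + \delta_1$. So $H^i_{(x)}(G'(R_1)) = 0$ by
  \eqref{eq:depth}, and \eqref{eq:tozero} is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
  By Proposition~\ref{p:formal} only \ref{e:CM} remains, and we may assume that
  $(R,\fm)$ is local and $\fp=\fm$. In positive characteristic $B(R^+) = R^+$,
  and we use Theorem~\ref{t:HHB}. In characteristic zero, apply
  Theorem~\ref{t:vanishing}.\ref{e:neg} with $r=0$ to all local rings of $R$. It
  gives $H^i_\fq(B(R^+)_\fq) = 0$ for all primes $\fq$ and all $i < \hgt \fq$.
  Over a catenary local domain this implies that every system of parameters is a
  regular sequence on $B(R^+)$, possibly with zero quotient
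  \cite[Cor.~2.8]{Bh}. Let $k$ be an algebraic closure of $R/\fm$. The map
  $R \to k$ extends to $R^+$ and induces a ring homomorphism
  $B(R^+)/\fm B(R^+) \to B(k)$. Since $B(k) \neq 0$, we get
  $\fm B(R^+) \neq B(R^+)$.
\end{proof}

\section{The closure operation}
\label{s:closure}

This section proves Theorem~\ref{t:closure}. Every homomorphism from a
noetherian ring $R$ to an a.i.c.\ domain factors through $(R/\fq)^+$ for some
minimal prime $\fq$. Therefore
\begin{equation}
  \label{eq:kernel}
  N^B = \ker\big(E \to B_R \otimes_R E/N\big), \quad \text{where }
  B_R = \prod_{\fq \text{ minimal}} B((R/\fq)^+).
\end{equation}

\subsection{First properties}

\begin{proof}[Proof of parts \ref{e:pers} and \ref{e:plus}--\ref{e:colon}]
  \ref{e:pers} The first claims follow from \eqref{eq:kernel}, because $N$ and
  $N^B$ generate the same $B_R$-submodule of $B_R \otimes_R E$. Persistence is
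  clear from Definition~\ref{d:closure}.

  \ref{e:plus} This follows from Theorem~\ref{t:main}.\ref{e:modn}.

  \ref{e:finite} By lying over, every homomorphism from $R$ to an a.i.c.\ domain
  extends to $S$.

  \ref{e:reg} Let $Q$ be the completion of $R$ at a maximal ideal $\fm$. A
  balanced big Cohen--Macaulay algebra over a regular local ring is faithfully
  flat \cite[6.7]{HH92}. So $B(Q^+)$ is faithfully flat over $R_\fm$, and
  $(N^B/N)_\fm=0$.

  \ref{e:colon} The elements $x_1, \dots, x_m$ form a system of parameters of
  $R/\fq$ for each minimal prime $\fq$. Hence they are a regular sequence on
  $B_R$.
\end{proof}

\subsection{Regular base change}

\begin{proof}[Proof of part \ref{e:base}]
  Persistence gives $S \otimes_R N^B \subset (S \otimes_R N)^B$. For the other
  inclusion we replace $E$ by $E/N^B$. So we assume that $0^B=0$ in $E$. We take
  $u \in S \otimes_R E$ in the $B$-closure of zero and show that $u=0$.

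  \emph{Step 1: $S$ is the strict henselization of $R$ at a prime.} The map
  $E \to B_R \otimes_R E$ is injective, and $S$ is flat over $R$. It therefore
  suffices to show that $u$ vanishes in $S \otimes_R B(A) \otimes_R E$ for each
  a.i.c.\ domain $A$ over $R$. This is a module over $S \otimes_R A$, which is a
  filtered colimit of \'etale $A$-algebras. Consider a prime of $S \otimes_R A$,
  lying over $\fn \subset A$. Since $A_\fn$ is strictly henselian, the local
  ring at this prime is $A_\fn$. By Theorem~\ref{t:main}.\ref{e:loc} the
  corresponding localization of our module is
  \[
    A_\fn \otimes_A B(A) \otimes_R E = B(A_\fn) \otimes_S (S \otimes_R E).
  \]
  The element $u$ vanishes there by Definition~\ref{d:closure}.

  \emph{Step 2: $S$ is smooth over $R$.} Assume that $u \neq 0$. Choose a prime
  filtration $0 = E_0 \subset \dots \subset E_l = E$. Let $j$ be minimal with
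  $u \in S \otimes_R E_j$, and let $E_j/E_{j-1} \cong R/\fp$. The image of $u$
  in $S/\fp S$ is nonzero. By flatness it is a nonzero function on the fiber of
  $\Spec S$ over $\fp$. This fiber is smooth, so the function is nonzero at some
  point with values in a separable closure of the residue field of $\fp$. By
  smoothness this point lifts to an $R$-algebra homomorphism
  $\sigma \colon S \to R_\fp^{\mathrm{sh}}$ to the strict henselization. Then
  $\sigma(u)$ is a nonzero element of
  $R_\fp^{\mathrm{sh}} \otimes_R E_j \subset R_\fp^{\mathrm{sh}} \otimes_R E$.
  By persistence it lies in the $B$-closure of zero. This contradicts Step~1.

  \emph{Step 3: the general case.} By Theorem~\ref{t:Popescu}, $S$ is a filtered
  colimit of smooth $R$-algebras $S_\lambda$. For large $\lambda$ the element
  $u$ comes from compatible elements $u_\lambda \in S_\lambda \otimes_R E$. Let
  $\fq_1, \dots, \fq_l$ be the minimal primes of $S$, and let $\fq_{j,\lambda}$
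  be the preimage of $\fq_j$ in $S_\lambda$. The ring $(S/\fq_j)^+$ is the
  directed union of the rings $(S_\lambda/\fq_{j,\lambda})^+$. So we may fix
  $\lambda$ such that $u_\lambda$ vanishes in
  $B((S_\lambda/\fq_{j,\lambda})^+) \otimes_R E$ for all $j$.

  The finitely generated ideal $\prod_j \fq_{j,\lambda}$ becomes nilpotent in
  $S$, hence in some $S_\mu$. Consider a homomorphism from $S_\mu$ to an a.i.c.\
  domain. Its restriction to $S_\lambda$ kills some $\fq_{j,\lambda}$, and so it
  factors through $(S_\lambda/\fq_{j,\lambda})^+$. This shows that $u_\mu$ lies
  in the $B$-closure of zero. By Step~2 we get $u_\mu=0$, and hence $u=0$.
\end{proof}

\subsection{The Brian\c{c}on--Skoda theorem}

We use the familiar argument with a Koszul complex on a blowup, cf.\ \cite{Li}.

\begin{proof}[Proof of part \ref{e:BS}]
  The second inclusion follows from persistence, part~\ref{e:reg} for discrete
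  valuation rings, and the valuative criterion for integral closure.

  Put $k = n+r-1$ and let $z \in \ol{I^k}$. Fix a homomorphism $R \to A$ to an
  a.i.c.\ domain. Choose a polynomial ring $P$ over $\bZ$ in finitely many
  variables and a homomorphism $P \to R$ with the following two properties.
  Certain variables $F_1, \dots, F_r$ map to the given generators of $I$. If
  $J = (F_1, \dots, F_r)$, then an equation of integral dependence of $z$ over
  $I^k$ lifts to a polynomial $Z^m + \sum c_iZ^{m-i}$ with $c_i \in J^{ki}$.
  Extend $P \to A$ to $P^+$. The polynomial splits over $P^+$, and one of its
  roots $\zeta$ has the same image in $A$ as $z$. It suffices to show that
  $\zeta \in J^nB(P^+)$.

  Let $Y \subset \bP^{r-1}_P$ be the blowup of $J$, so that $\cO_Y(1) = J\cO_Y$.
  Since $\zeta/F_j^k$ is integral over the coordinate ring of the $j$-th chart,
  $\zeta$ defines a section of $\cO_Y^+(k)$, and hence of $\cB_Y(k)$. The Koszul
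  complex of $F_1, \dots, F_r$ gives exact complexes
  \[
    0 \to \cB_Y(l-r) \to \dots \to \cB_Y(l-1)^{\oplus r} \to \cB_Y(l) \to 0.
  \]
  If $l \geq r$, no term has higher cohomology, by
  Theorem~\ref{t:vanishing}. So the map
  $\Gamma(Y, \cB_Y(l-1))^{\oplus r} \to \Gamma(Y, \cB_Y(l))$ is surjective. Use
  this for $l = k, k-1, \dots, r$. It shows that $\zeta$ is a linear combination
  of the monomials of degree $n$ in the $F_j$, with coefficients in
  $\Gamma(Y, \cB_Y(r-1))$. Now apply the maps induced by the inclusions
  $\cO_Y(l) \subset \cO_Y$, and use $\Gamma(Y, \cB_Y) = B(P^+)$.
\end{proof}

\appendix

\section{Approximation of parameters}
\label{s:appendix}

A system of parameters can generate an ideal of too small a height in a finitely
generated subring. The following result restores the height at the price of a
homomorphism that need not be injective. Arguments of this type go back to
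Hochster \cite{Ho75}, see also \cite[\S 5]{Bh}. We prove the version we need.

\begin{proposition}
  \label{p:approx}
  Let $R$ be an excellent local domain of characteristic zero, with system of
  parameters $x = (x_1, \dots, x_m)$. Let $\fn$ be a maximal ideal of $A=R^+$,
  and let $R_0 \subset A$ be a finitely generated subring containing $x$. Then
  $R_0 \to A_\fn$ factors as $R_0 \subset R_1 \to A_\fn$, where $R_1$ is a
  finitely generated domain with $\hgt(xR_1) \geq m$.
\end{proposition}

\begin{proof}
  The normalization of $R[R_0]$ is finite over $R$. Its localization at the
  contraction of $\fn$ has dimension $m$, by the dimension formula. We replace
  $R$ by this localization. So $R$ is normal and contains $R_0$, and its
  completion $R^\wedge$ is a domain. The local homomorphism $R \to A_\fn$
  extends to the henselization of $R$. By Theorem~\ref{t:Popescu}, any finitely
  generated $R_0$-algebra that maps to $R^\wedge$ over $R_0$ also maps to this
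  henselization over $R_0$. Hence it suffices to factor $R_0 \to R^\wedge$
  through a finitely generated domain $R_1$ with $\hgt(xR_1) \geq m$. The map
  $R_0 \to R_1$ is then automatically injective.

  By Cohen's structure theorem, $R^\wedge$ is finite over a regular subring $Q$
  of one of the following two forms.
  \begin{itemize}
  \item $Q = k[[y_1, \dots, y_m]]$ for a field $k$ of characteristic zero. Put
    $P = \bZ[y_1, \dots, y_m]$.
  \item $Q = V[[y_2, \dots, y_m]]$ for a complete discrete valuation ring $V$
    with uniformizer $y_1 = p$. Put $P = \bZ[y_2, \dots, y_m]$.
  \end{itemize}
  In both cases $y = (y_1, \dots, y_m)$ is a regular sequence in $P$ and a
  system of parameters of $R^\wedge$. The homomorphism $P \to Q$ is regular,
  because $\bZ \to k$ and $\bZ \to V$ are regular and polynomial rings over $k$
  and $V$ are excellent. We may enlarge $R_0$ inside $R^\wedge$. So we assume
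  that $P \subset R_0$, and that $xR_0$ and $yR_0$ have the same radical.

  By Theorem~\ref{t:Popescu}, $Q$ is a filtered colimit of smooth $P$-algebras
  $Q_\mu$. Passing to connected components, we may assume that they are regular
  domains. By flatness, every prime of $Q_\mu$ that contains $y$ has height at
  least $m$. The finite $Q$-algebra $R^\wedge$ descends to a finite
  $Q_\lambda$-algebra $C_\lambda$ for some $\lambda$. Put
  $C_\mu = Q_\mu \otimes_{Q_\lambda} C_\lambda$ for $\mu \geq \lambda$, so that
  $R^\wedge = \colim C_\mu$. Choose $0 \neq c \in Q$ such that $R^\wedge[1/c]$
  is free over $Q[1/c]$. For large $\mu$ the element $c$ lifts to $Q_\mu$, the
  module $C_\mu[1/c]$ is free over $Q_\mu[1/c]$, and the $P$-algebra
  homomorphism $R_0 \to R^\wedge$ factors through $C_\mu$.

  Let $\fq$ be a minimal prime of $C_\mu$ contained in the kernel of
  $C_\mu \to R^\wedge$, and put $R_1 = C_\mu/\fq$. Since $c \notin \fq$,
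  flatness shows that $\fq$ contracts to zero in $Q_\mu$. So $R_1$ is a domain
  that is a finite extension of the normal domain $Q_\mu$. By going down,
  $\hgt(xR_1) = \hgt(yR_1) \geq m$.
\end{proof}

\end{document}
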